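\documentclass[11pt,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Lab}{\mathscr{L}}
\newcommand{\Inv}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
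\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title[Completeness of closed manifolds modeled on $\SO(n,1)$]{Completeness of closed manifolds modeled on $\SO(n,1)$ and on its Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed manifold locally modeled on the group $\SO(n,1)_0$ with its bi-invariant metric, or on the Lie algebra $\mathfrak{so}(n,1)$ with its adjoint action, is complete.
For $n=2$ these are theorems of Klingler and Carri\`ere.
The proof studies the Lipschitz constant of the velocity field along which the boundary of an incomplete isotropic slice would have to move.
We draw two consequences from the method.
(1) The universal cover of a compact complex threefold with a holomorphic Riemannian metric is $\CC^3$ or $\SL_2(\CC)$.
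(2) The Markus conjecture holds for flat Hermite--Lorentz manifolds of complex dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SO(n,1)_0$ be the group of orientation-preserving isometries of the hyperbolic space~$\HH^n$, and let $\g$ be its Lie algebra.
The Killing form has signature $(n,\frac{n(n-1)}{2})$.
It makes $G$ a pseudo-Riemannian symmetric space, on which $G\times G$ acts isometrically by $(g_1,g_2)\cdot g=g_2gg_1^{-1}$.
It also makes $\g$ a flat space, on which $G\ltimes\g$ acts by affine isometries.
A manifold is \emph{modeled on} $G$ or on~$\g$ if it has an atlas with values in that space and with transition maps in the corresponding group.
It is \emph{complete} if its developing map is a covering; this is equivalent to geodesic completeness.

In indefinite signature, a closed manifold need not be geodesically complete.
For $n=2$ our two models are the anti-de Sitter and Minkowski spaces of dimension three, and completeness of closed manifolds follows from the theorems of Carri\`ere \cite{car89} and Klingler \cite{kli96} on Lorentzian manifolds of constant curvature.
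Both proofs use the fact that the translates of a small ball by the holonomy can only flatten onto \emph{hypersurfaces}, which forces the universal cover to be convex.
For $n\geq 3$ the translates flatten in codimension $n-1$.
The limits no longer separate, and nothing obviously prevents the developing map from winding around them, as it does for complex projective structures on surfaces.

The case $n=3$ has received particular attention, because $G$ is then $\PSL_2(\CC)$ and the two models are the holomorphic Riemannian threefolds of constant curvature.
Ghys \cite{ghy95} used structures modeled on $\SL_2(\CC)$ to describe the deformations of its compact homogeneous quotients, and showed that small deformations are complete.
Dumitrescu--Zeghib \cite{dz09} reduced the uniformization of all compact holomorphic Riemannian threefolds to the completeness problem for the two models, which they left open.
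We solve this problem here, for every~$n$.

\subsection{Completeness in the curved case}

Our main result is the following.

\begin{Theorem}\label{thm:group}
For $n\geq 3$, every closed manifold modeled on $G=\SO(n,1)_0$ is complete.
\end{Theorem}

The closest earlier work is that of Tholozan \cite{tho15}.
He proved, for any simple group $G$ of real rank one, that completeness holds for \emph{Kleinian} manifolds, that is, for quotients of an open subset of the model.
He deduced that the complete structures on a given closed manifold form a union of connected components of the deformation space.
Theorem~\ref{thm:group} makes no assumption on the developing map or on the holonomy, and shows that for $\SO(n,1)_0$ there are no other components.
We do not treat the other groups of rank one.

Complete manifolds modeled on~$G$ are well understood, by work of Kassel \cite{kas08} and Gu\'eritaud--Kassel \cite{gk17}, and their description now applies to all closed manifolds.

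\begin{Corollary}\label{cor:fibration}
For $n\geq 3$, every closed manifold modeled on $\SO(n,1)_0$ has a finite cover which fibers over a closed hyperbolic $n$-manifold, with fiber $\Spin(n)$.
\end{Corollary}

\subsection{Completeness in the flat case}

The Markus conjecture predicts that a closed affine manifold with a parallel volume form is complete.
Our method establishes it for two families of linear holonomy groups.

\begin{Theorem}\label{thm:flat}
Let $M$ be a closed affine manifold whose linear holonomy is contained in one of the following groups:
\begin{enumerate}
  \item $\SO(n,1)_0$ acting on its Lie algebra, with $n\geq 3$;
  \item $\UU(n,1)$ acting on $\CC^{n,1}$, with $n\geq 2$.
\end{enumerate}
Then $M$ is complete.
\end{Theorem}

The manifolds in~(2) are the flat \emph{Hermite--Lorentz} manifolds.
For Kleinian manifolds, case~(2) and the case $n=3$ of~(1) are due to Tholozan \cite{tho15}.
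Diaf--Galiay--Hanounah have recently proved completeness of Kleinian flat manifolds of signature $(2,2)$ \cite{dgh1}; see \cite{dgh2} for their further work on Kleinian manifolds with parallel volume.
To our knowledge, neither case of Theorem~\ref{thm:flat} was known without the Kleinian assumption.

\subsection{Holomorphic Riemannian threefolds}

A \emph{holomorphic Riemannian metric} on a complex manifold is a holomorphic field of nondegenerate complex quadratic forms on the tangent spaces.
By the main theorem of \cite{dz09}, a compact connected complex threefold with such a metric has a finite unramified cover carrying one of constant curvature.
Taking $n=3$ in Theorems \ref{thm:group} and~\ref{thm:flat}, we obtain:

\begin{Corollary}\label{cor:holo}
On a compact connected complex threefold, every holomorphic Riemannian metric of constant curvature is complete.
If the threefold carries any holomorphic Riemannian metric, then its universal cover is biholomorphic to $\CC^3$ or to $\SL_2(\CC)$.
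\end{Corollary}

\subsection{Maximal stretching on the boundary}

Let $M$ be a closed manifold modeled on~$G$, with developing map $D:\Mt\to G$ and holonomy $(j,\rho):\pi_1(M)\to G\times G$.
For $\xi,\eta\in\partial_{\infty}\HH^n$, the set $\{g\in G\,|\,g\xi=\eta\}$ is a coset of a parabolic subgroup.
It is foliated by cosets of the unipotent radical, which are isotropic copies of~$\RR^{n-1}$.
We call \emph{leaves} and \emph{slices} the connected components of the preimages under~$D$ of these two kinds of cosets.
A slice inherits a flat Riemannian metric from~$\RR^{n-1}$.
If $M$ is incomplete, then some slice has a nonempty metric boundary.

Choose a $j$-equivariant map $p:\Mt\to\HH^n$ and set $q(y)=D(y)\,p(y)$.
We shall see that at each boundary point of a slice, the pair $(p,q)$ has a limit in $\partial_{\infty}\HH^n\times\partial_{\infty}\HH^n$.
We call this limit the \emph{label} of the boundary point.
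Most of the paper is devoted to the following statement.

\begin{Theorem}\label{thm:labels}
Let $n\geq 3$.
The labels occurring in a given leaf either all have the same first coordinate, or all have the same second coordinate.
\end{Theorem}

The proof adapts the main idea of Danciger--Gu\'eritaud--Kassel \cite{dgk16}, which builds on Thurston's theory of stretch maps \cite{thu86}.
In \cite{dgk16} completeness is a hypothesis.
A family of geodesics of the model is encoded there by a vector field, and whether the geodesics collide is decided by an optimal Lipschitz constant.
That constant is studied through maximally stretched segments, Lipschitz extension, and the flow of a field along straight lines.
We apply this scheme to the \emph{missing} points of~$\Mt$.

As a slice moves inside its leaf, its boundary points move by an explicit affine rule which depends only on their labels.
Since $M$ is compact, their velocities are Lipschitz for the path metric of the slice, with a constant independent of time.
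The best constant is almost achieved along almost straight paths.
If it exceeded a critical value, then we could push the two ends of such a path toward each other and increase it further.
So the Lipschitz bound improves itself to a sharp one, from which we derive Theorem~\ref{thm:labels}.
It follows that if $M$ were incomplete, one of $j,\rho$ would fix a point at infinity, and we rule this out by a volume argument.

The last steps use classical ideas: the maximal balls of Kulkarni--Pinkall \cite{kp94}, the half-space argument of Fried \cite{fri80}, and the cohomological nature of affine volume discovered by Goldman--Hirsch \cite{gh84}.
Volume-expanding flows are used for a similar purpose in \cite{kli96,tho15}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and collects facts on incomplete flat Riemannian manifolds.
Section~\ref{sec:motions} contains two general tools about Lipschitz motions of such manifolds.
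In Section~\ref{sec:slices} we define slices and labels and describe how they move.
Theorem~\ref{thm:labels} is proved in Section~\ref{sec:rigidity}, and Theorem~\ref{thm:group} and Corollary~\ref{cor:fibration} in Section~\ref{sec:complete}.
Section~\ref{sec:flat} treats the flat case, where the analogue of Theorem~\ref{thm:labels} is much easier, and ends with the proof of Corollary~\ref{cor:holo}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Lifts}

Closed manifolds are assumed connected.
We shall often use two properties of a local diffeomorphism between manifolds.
Two lifts of a map defined on a connected space are equal as soon as they agree at one point.
If a compact path lifts, then so do nearby paths from nearby starting points, and the lift varies continuously.

\begin{Lemma}\label{lem:covering}
Let $D$ be a local diffeomorphism from a connected manifold to a connected Lie group~$H$.
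If the pullbacks of the fields in some basis of left-invariant (or of right-invariant) vector fields are complete, then $D$ is a covering.
\end{Lemma}

\begin{proof}
Let $(Y_i)$ be the basis, say left-invariant.
The map $(t_i)\mapsto\prod_i e^{t_iY_i}$ takes a small cube diffeomorphically to a neighborhood $\mathcal{U}$ of $1\in H$.
Composing the flows, we get a section of~$D$ over $D(y)\,\mathcal{U}$ through every point~$y$.
Hence small connected open subsets of~$H$ are evenly covered.
\end{proof}

\subsection{Hyperbolic space}

Let $m=n-1\geq 2$ and $E=\RR^m$.
We use the upper half-space model $\HH^n=E\times\RR_{>0}$, with boundary $\Sph=E\cup\{\infty\}$.
The stabilizer of $\infty$ in~$G$ is $NC$, where $N$ is the group of translations $T_b:x\mapsto x+b$ and $C=\RR_{>0}\times\SO(m)$ is the group of linear similarities.
The Lie algebra $\cc$ of~$C$ is given the operator norm.
Since $m\geq 2$, the group $C$ is transitive on $E\smallsetminus\{0\}$, and
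\begin{equation}\label{eqn:transitive}
\cc\cdot x=E\qquad\text{for all }x\in E\smallsetminus\{0\}.
\end{equation}

We view elements of~$\g$ as conformal vector fields on~$E$; they are polynomial of degree at most two.
There is a family of Euclidean norms $(\|\cdot\|_x)_{x\in\HH^n}$ on~$\g$ with $\|\Ad(g)Y\|_{gx}=\|Y\|_x$.
We normalize it so that the constant field $b\in E$ has norm $|b|/h$ at $(u,h)\in\HH^n$.
By homogeneity, there is a constant $C_0$ such that
\begin{equation}\label{eqn:norm}
\|Y\|_{(u,h)}\leq C_0\Big(\frac{|Y(u)|}{h}+|\dd_uY|+h\,|\dd^2Y|\Big).
\end{equation}

\subsection{Riemann domains}

A \emph{Riemann domain} over a Euclidean space~$E$ is a connected manifold $F$ with a local diffeomorphism $b:F\to E$.
We give $F$ the pulled-back flat metric, with path distance~$d$.
Let $\Fb$ be the metric completion and $\partial F=\Fb\smallsetminus F$.
Lipschitz maps on~$F$, such as~$b$, extend to~$\Fb$.
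Note that $\Fb$ need not be locally compact.

If $\partial F=\emptyset$, then $b$ is an isometry onto~$E$.
Otherwise we set
$$r(y):=d(y,\partial F),$$
and for $y\in F$ we denote by $B(y)$ the open ball of center $y$ and radius $r(y)$.
The map $b$ takes $B(y)$ isometrically to a Euclidean ball, and takes its closure $\overline{B}(y)\subset\Fb$ isometrically to the closed ball.
By compactness, $\overline{B}(y)$ meets $\partial F$.
The points of $\overline{B}(y)\cap\partial F$ are the \emph{contacts} of~$y$.
We say that a convex subset of~$E$ \emph{lifts through}~$y$ if $b$ has a section over it whose image contains~$y$.

The next lemma is a version of Motzkin's theorem on sets with unique nearest points.

\begin{Lemma}\label{lem:halfspace}
Suppose that every $y\in F$ has exactly one contact $\pi(y)$, and let $e(y)=(b(y)-b(\pi(y)))/r(y)$.
\begin{enumerate}
  \item The half-space $\{x\in E\,|\,\langle x-b(\pi(y)),e(y)\rangle>0\}$ lifts through~$y$, and $\pi$ is constant on the ray issued from $\pi(y)$ through~$y$.
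  \item The map $b\circ\pi$ is locally $1$-Lipschitz.
  \item If $b\circ\pi$ is constant, then $\partial F$ is a single point.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $y_k\to y$, then the radius from $y_k$ to $\pi(y_k)$ lies in $B(y)$, except for a final piece whose length tends to~$0$.
So every subsequence of $(\pi(y_k))$ accumulates on a contact of~$y$, and $\pi$ is continuous.
For $y'$ near~$y$ we have $r(y')\leq|b(y')-b(\pi(y))|$, and the same holds with $y$ and $y'$ exchanged.
Hence $r$ is of class $C^1$, with gradient~$e$.

By Peano's theorem, $e$ has an integral curve starting at~$y$.
It is defined for all positive times, since $r$ increases along it at unit speed.
Together with the radius from $\pi(y)$ to~$y$, it is a shortest path from $\partial F$ to each of its points.
So it is a straight ray on which $\pi$ is constant.
The union of the balls $B(y')$, for $y'$ on this ray, is the half-space of~(1).

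Let $y'$ be close to~$y$.
The point $b(\pi(y'))$ is not in this half-space, for otherwise the closed radius from $y'$ to $\pi(y')$ would lie in~$F$.
Thus $\Delta=b(\pi(y'))-b(\pi(y))$ satisfies $\langle\Delta,e(y)\rangle\leq 0$, and similarly $\langle\Delta,e(y')\rangle\geq 0$.
It follows that $|\Delta|^2\leq\langle\Delta,b(y')-b(y)\rangle$, which gives~(2).
If $\Delta=0$, then the radius from $y'$ to $\pi(y')$ lies in $\overline{B}(y)$, and $\pi(y')=\pi(y)$.
So in~(3) the map $\pi$ is constant, and we conclude because its image is dense in~$\partial F$.
\end{proof}

\section{Lipschitz motions of Riemann domains}\label{sec:motions}

In this section $F$ is a Riemann domain with $\partial F\neq\emptyset$.
We first show that a Lipschitz constant on $\partial F$ can be computed on pairs of points joined by an almost straight path.
We then show that any Lipschitz extension of a motion of $\partial F$ can be realized for a definite time.

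\subsection{Almost straight pairs}

If $\Fb$ had polygonal geodesics with vertices in~$\partial F$, the following lemma would be proved by subdividing a geodesic.
We use instead the geodesics of a slightly larger complete metric.

\begin{Lemma}\label{lem:straight}
Let $\delta$ be a pseudometric on $\partial F$ such that $k:=\sup\delta/d$ is positive and finite.
Then there are pairs $\alpha_i\neq\beta_i$ in $\partial F$ with
$$\frac{\delta(\alpha_i,\beta_i)}{d(\alpha_i,\beta_i)}\longrightarrow k\qquad\text{and}\qquad\frac{|b(\beta_i)-b(\alpha_i)|}{d(\alpha_i,\beta_i)}\longrightarrow 1.$$
\end{Lemma}

\begin{proof}
Fix $0<\theta<1/10$ and set $\eps=\theta^3/576$.
Choose $\alpha\neq\beta$ with $\delta(\alpha,\beta)\geq(k-\theta)\,d(\alpha,\beta)$, and rescale $d$ and~$\delta$ so that $d(\alpha,\beta)=1$.
Choose $x,x'\in F$ within distance $\eps$ of $\alpha,\beta$.
Smoothing the $1$-Lipschitz function~$r$ with a partition of unity, we find a smooth function $\varrho$ on~$F$ with $r/2\leq\varrho\leq 2r$ and $|\nabla\varrho|\leq 2$.

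For $\lambda>0$ the metric $(1+\lambda/\varrho)\,|\dd b|$ is complete.
Let $\gamma:[0,\ell]\to F$ be a minimizing geodesic from $x$ to~$x'$ for this metric, parametrized by flat arc length, and write $r(t)=r(\gamma(t))$.
As $\lambda\to 0$ its weighted length tends to $d(x,x')$.
So we may fix $\lambda$ such that
$$1-2\eps\leq\ell\leq 1+3\eps\qquad\text{and}\qquad\int_0^{\ell}\frac{\lambda}{r(t)}\,\dd t\leq\eps.$$
By the geodesic equation, the Euclidean curvature of $b\circ\gamma$ is at most $|\nabla\log(1+\lambda/\varrho)|\leq 8\lambda/r^2$.

The compact set $J=\{t\in[\frac14,\frac34]\,|\,\lambda\leq 4\eps\,r(t)\}$ has measure at least $1/4$.
For $t\in J$, let $I_t$ be the largest open interval around~$t$ on which $r(t')>\theta|t'-t|$.
Since $r(0),r(\ell)\leq\eps$, its endpoints lie in $(0,\ell)$, and the values of $r$ at these endpoints add up to $\theta|I_t|$.
On $I_t$ we also have $r(t')\geq r(t)-|t'-t|$, hence $r(t')\geq\frac{\theta}{3}(r(t)+|t'-t|)$.
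The total curvature on~$I_t$ is therefore at most $144\lambda/(\theta^2r(t))\leq\theta$.
Let $\alpha_t,\beta_t$ be contacts of the two endpoints of $\gamma(I_t)$.
Then
\begin{equation}\label{eqn:chord}
(1-2\theta)\,|I_t|\leq|b(\beta_t)-b(\alpha_t)|\leq d(\alpha_t,\beta_t)\leq(1+\theta)\,|I_t|.
\end{equation}

A minimal finite cover of~$J$ by intervals $I_t$ splits into two families of disjoint intervals.
One of these families has total length $S\geq 1/8$.
Apply the triangle inequality for~$\delta$ to the chain from $\alpha$ to~$\beta$ through the points $\alpha_t,\beta_t$ of this family, and use $\delta\leq kd$ on the gaps.
This gives
$$\sum_t\delta(\alpha_t,\beta_t)\geq k-\theta-k\,(\ell-S+\theta S+2\eps)\geq\big(k-O(\theta)\big)\,S.$$
So $\delta(\alpha_t,\beta_t)\geq(k-O(\theta))\,|I_t|$ for some~$t$.
We conclude by \eqref{eqn:chord}, letting $\theta\to 0$.
\end{proof}

\subsection{Realizing an extension}

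\begin{Definition}\label{def:motion}
A \emph{$K$-Lipschitz motion} of~$F$ consists of a manifold $W$, a local diffeomorphism $(t,b):W\to\RR\times E$, and a smooth map $w:W\to E$, such that:
\begin{itemize}
  \item the level sets $F_t$ of~$t$ are connected, and $F_0=F$;
  \item $w$ is $K$-Lipschitz on each Riemann domain~$F_t$;
  \item the vector field $(\dot{t},\dot{b})=(1,w)$ is complete.
\end{itemize}
\end{Definition}

Let $\varphi_t:F\to F_t$ be the flow.
By Gronwall's lemma, $\varphi_t$ is $e^{K|t|}$-bi-Lipschitz and $b\circ\varphi_t-b$ is $(e^{K|t|}-1)$-Lipschitz.
In particular $\varphi_t$ extends to a homeomorphism $\Fb\to\Fb_t$.

\begin{Lemma}\label{lem:realize}
For all $K,\Lambda\geq 0$ there is $t_0\in(0,1]$ with the following property.
Consider a $K$-Lipschitz motion of~$F$ and a continuous family of maps $x_t:\Fb\to E$, for $|t|\leq 1$.
Suppose that $x_t-b$ is $\Lambda|t|$-Lipschitz and that $x_t=b\circ\varphi_t$ on~$\partial F$.
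Then there are continuous maps $\psi_t:\Fb\to\Fb_t$, for $|t|\leq t_0$, with
$$\psi_0=\mathrm{Id},\qquad\psi_t(F)\subset F_t,\qquad\psi_t=\varphi_t\text{ on }\partial F,\qquad b\circ\psi_t=x_t,$$
and $\psi_t(y)$ is continuous in $(t,y)$ for $y\in F$.
Moreover, for $\alpha,\beta\in\Fb$ at distance~$d$,
\begin{equation}\label{eqn:length}
d(\psi_t\alpha,\psi_t\beta)^2\leq|x_t(\beta)-x_t(\alpha)|^2+\Big(\sqrt{d^2-|b(\beta)-b(\alpha)|^2}+\Lambda|t|\,d\Big)^2.
\end{equation}
\end{Lemma}

\begin{proof}
The map $x_t-b\circ\varphi_t$ vanishes on~$\partial F$, so its norm at $y\in F$ is at most $(\Lambda|t|+e^{K|t|}-1)\,r(y)$.
On the other hand $r(\varphi_ty)\geq e^{-K|t|}r(y)$.
For $|t|\leq t_0(K,\Lambda)$, we can thus define $\psi_t(y)$ as the point of $B(\varphi_ty)$ above $x_t(y)$.
It is at distance $O(r(y))$ from $\varphi_t(y)$, so $\psi_t$ extends continuously by $\varphi_t$ on~$\partial F$.

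Join $\alpha$ to~$\beta$ by a path $\gamma:[0,1]\to\Fb$ of constant speed~$\ell$, with interior in~$F$.
The squared length of $\psi_t\circ\gamma$ is at most $\int_0^1|(x_t\circ\gamma)'|^2$.
The function $(x_t\circ\gamma)'$ has mean $x_t(\beta)-x_t(\alpha)$, and its standard deviation is at most $\sqrt{\ell^2-|b(\beta)-b(\alpha)|^2}+\Lambda|t|\ell$.
Letting $\ell\to d$ gives \eqref{eqn:length}.
\end{proof}

\section{Slices and leaves}\label{sec:slices}

In Sections \ref{sec:slices} to~\ref{sec:complete}, we fix $n\geq 3$ and a closed manifold $M$ modeled on~$G$, with fundamental group~$\Gamma$.
The developing map satisfies $D(\gamma y)=\rho(\gamma)D(y)j(\gamma)^{-1}$.

\subsection{Slices and labels}

Since $\HH^n$ is contractible, there is a smooth $j$-equivariant map $p:\Mt\to\HH^n$.
The map $q=Dp$ is $\rho$-equivariant.
The formula
$$\|\dot{y}\|:=\|D^{-1}\dot{D}\|_{p(y)}=\|\dot{D}D^{-1}\|_{q(y)}$$
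defines a $\Gamma$-invariant Riemannian metric on~$\Mt$.
As $M$ is closed, this metric is complete, and $p,q$ are $K$-Lipschitz for some constant~$K$, which we fix.

\begin{Definition}
A \emph{frame} is a pair $(a,c)\in G\times G$.
A \emph{slice} for this frame is a connected component $F$ of $\{y\in\Mt\,|\,cD(y)a^{-1}\in N\}$.
We define $b,u,v:F\to E$ and $h:F\to\RR_{>0}$ by
$$cD(y)a^{-1}=T_b,\qquad a\,p(y)=(u,h),\qquad c\,q(y)=(v,h).$$
\end{Definition}

Thus $(F,b)$ is a Riemann domain, and
$$b=v-u.$$
The slice $F$ is a closed submanifold of~$\Mt$, with induced metric $|\dd b|/h$.
This metric is complete.
Comparing it with the hyperbolic metric $|\dd(u,h)|/h$, we find that
\begin{equation}\label{eqn:lipschitz}
u,\ v,\ h\ \text{ are $K$-Lipschitz for the flat metric of }F.
\end{equation}
The function $h$ vanishes on~$\partial F$, by completeness of $|\dd b|/h$.
Hence $(p,q)$ has a limit at each point $\alpha\in\partial F$, namely
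$$\big(a^{-1}u(\alpha),\,c^{-1}v(\alpha)\big)\in\Sph\times\Sph.$$
This is the \emph{label} of~$\alpha$.

\begin{Remark}\label{rem:symmetry}
The map $y\mapsto D(y)^{-1}$ is also a developing map on~$\Mt$, and it is a covering if and only if $D$ is.
Passing to it exchanges $j$ with~$\rho$, $p$ with~$q$, $a$ with~$c$, and $u$ with~$v$.
It preserves slices, changes $b$ to~$-b$, and exchanges the two coordinates of each label.
We refer to this as \emph{symmetry}.
\end{Remark}

\subsection{Moving the frame}\label{subsec:moving}

Let $Y,Y'\in\g$, and consider the frames $(a_t,c_t)=(e^{tY}a,e^{tY'}c)$.
The pairs $(t,y)$ with $c_tD(y)a_t^{-1}\in N$ form a closed submanifold of $\RR\times\Mt$, with local coordinates $(t,b)$.
On it we consider the vector field
\begin{equation}\label{eqn:field}
\dot{t}=1,\qquad\dot{b}=w:=Y'(v)-Y(u),
\end{equation}
and we denote its local flow by~$\varphi_t$.
Differentiating $D=c_t^{-1}T_ba_t$ along a trajectory, we see that $\Ad(a_t)(D^{-1}\dot{D})$ is the field $x\mapsto Y(x)+\dot{b}-Y'(x+b)$.
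By the choice of~$w$, this field vanishes at~$u$.
So \eqref{eqn:norm} bounds the speed of the trajectory in~$\Mt$:
\begin{equation}\label{eqn:speed}
\|\dot{y}\|\leq C_0\big(|\dd_uY|+|\dd_vY'|+h\,|\dd^2Y|+h\,|\dd^2Y'|\big).
\end{equation}
By \eqref{eqn:lipschitz}, the differential of~$w$ along a slice satisfies
\begin{equation}\label{eqn:dw}
|\dd w|\leq K\big(|\dd_uY|+|\dd_vY'|\big).
\end{equation}

\begin{Lemma}\label{lem:leafmotion}
Let $Y=\sigma\in\cc$ with $|\sigma|\leq 1$, and $Y'=0$.
Then \eqref{eqn:field} defines a $K$-Lipschitz motion of~$F$, which preserves labels.
Thus, for $\alpha\in\partial F$,
\begin{equation}\label{eqn:boundary}
u(\varphi_t\alpha)=e^{t\sigma}u(\alpha)\qquad\text{and}\qquad v(\varphi_t\alpha)=v(\alpha).
\end{equation}
\end{Lemma}

\begin{proof}
The speed \eqref{eqn:speed} is at most~$C_0$, so the flow is complete.
The points $p(\varphi_ty)$ and $q(\varphi_ty)$ are within hyperbolic distance $KC_0|t|$ of $p(y)$ and $q(y)$.
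They therefore have the same limits in~$\Sph$ as $y\to\alpha$.
\end{proof}

For general $Y,Y'$ we only need a local statement.

\begin{Lemma}\label{lem:localmotion}
Let $\alpha\in\partial F$ and $A\subset F$.
Assume one of the following:
\begin{enumerate}
  \item $A$ is a path of finite length tending to~$\alpha$, and $Y,Y'$ are small enough;
  \item $Y(u(\alpha))=0$ and $Y'=0$, and $A$ is the intersection of~$F$ with a small enough ball centered at~$\alpha$.
\end{enumerate}
Then $\varphi_t$ is defined on~$A$ for $t\in[0,1]$, and multiplies the flat length of paths in~$A$ by at most a constant.
It takes a path of finite length tending to a boundary point to a path tending to a boundary point with the same label.
\end{Lemma}

\begin{proof}
Choose $R$ such that $|u|,|v|,h\leq R-1$ on~$A$.
As long as $|u|,|v|,h\leq R$ along a trajectory, its speed is at most a constant $S=O_R(|Y|+|Y'|)$.
During this time $p$ and~$q$ move by at most $KS$ in~$\HH^n$.
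In case~(1), $S$ is small and the frame moves little, so $(u,v,h)$ stays close to its initial value.
In case~(2), $(p,q)$ stays close to the label of~$\alpha$ in the compactification of $\HH^n\times\HH^n$, so $(u,v,h)$ stays close to $(u(\alpha),v(\alpha),0)$.
In both cases the bound $R$ is never reached, and the trajectory is defined on $[0,1]$.
The bound on lengths follows from \eqref{eqn:dw}.
The last assertion holds because $p$ and~$q$ move a bounded distance.
\end{proof}

\subsection{Leaves}\label{subsec:leaves}

For $(y,\xi)\in\Mt\times\Sph$, the \emph{leaf} $Q(y,\xi)$ is the connected component of~$y$ in $\{y'\in\Mt\,|\,D(y')\xi=D(y)\xi\}$.
A frame $(a,c)$ is \emph{adapted} to this leaf~$Q$ if $a\xi=cD(y)\xi=\infty$.
We can then write
$$cDa^{-1}=T_b\,s\quad\text{on }Q,$$
where $(s,b):Q\to C\times E$ is a local diffeomorphism.
The components of the level sets of~$s$ are slices for the frames $(sa,c)$; we call them the slices of~$Q$.
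In this way $u$ and~$v$ become functions on~$Q$.
Another choice of adapted frame gives the same slices, and changes $b$ on each of them by a similarity.

The motions of Lemma~\ref{lem:leafmotion} are the flows of the vector fields $(\dot{s},\dot{b})=(\sigma s,-\sigma u)$ on~$Q$.
Since $Q$ is connected, any two of its slices are related by finitely many such motions.
So all slices of~$Q$ have the same set of labels, which we denote by $\Lab(y,\xi)$.
For $\gamma\in\Gamma$, the set $\Lab(\gamma y,j(\gamma)\xi)$ is the image of $\Lab(y,\xi)$ under $(j(\gamma),\rho(\gamma))$.

\begin{Corollary}\label{cor:persistence}
Any element of $\Lab(y,\xi)$ belongs to $\Lab(y',\xi')$ for all $(y',\xi')$ close enough to $(y,\xi)$.
\end{Corollary}

\begin{proof}
Take an adapted frame with $s(y)=1$.
Join $y$, inside its slice, to a boundary point with the given label by a path of finite length.
For $(y',\xi')$ close to $(y,\xi)$, there are small $Y,Y'\in\g$ such that $(e^Ya,e^{Y'}c)$ is adapted to $Q(y',\xi')$.
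By Lemma~\ref{lem:localmotion}.(1), the label occurs in the slice through $\varphi_1(y)$.
The points $\varphi_1(y)$ and $y'$ are close to~$y$ and have the same image under the submersion $D(\cdot)\xi'$, so they lie in the same leaf.
\end{proof}

Given an adapted frame and $\sigma\in\cc$, we also define a vector field $X_{\sigma}$ on~$Q$ by
$$X_{\sigma}:\quad(\dot{s},\dot{b})=(\sigma s,0).$$
The fields $X_{\sigma}$ are not complete \emph{a priori}.
We always take $|\sigma|\leq 1$.

\section{Rigidity of the boundary of a slice}\label{sec:rigidity}

We now prove Theorem~\ref{thm:labels}.
Fix a leaf $Q$ whose slices have nonempty boundary, and an adapted frame.
The distance $r$ to the boundary in each slice is a continuous function on~$Q$, by Lemma~\ref{lem:leafmotion}.
The condition $u(\alpha)=0$ means that the label of~$\alpha$ has first coordinate $a^{-1}(0)$.
We can arrange this for any given boundary point by composing $a$ with a translation.

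In Section~\ref{subsec:sharp} we prove a sharp Lipschitz inequality.
In Section~\ref{subsec:propagation} we use it to show that the vanishing of~$u$ propagates along the boundary.
To start the propagation, we distinguish two cases, according to whether some point has two contacts (Section~\ref{subsec:two}) or not (Section~\ref{subsec:one}).

\subsection{The sharp inequality}\label{subsec:sharp}

Here is the form in which we use Lemma~\ref{lem:realize}.

\begin{Lemma}\label{lem:extend}
Let $F$ be a slice of~$Q$, let $\partial F\subset S\subset\Fb$, and let $\hat{u}:S\to E$ be a $\Lambda$-Lipschitz map equal to~$u$ on~$\partial F$.
Then for each~$\sigma$ and for $|t|\leq t_0$, where $t_0>0$ depends only on $K,\Lambda,m$, there are maps $\psi_t$ as in Lemma~\ref{lem:realize} with
$$b\circ\psi_t=b-(e^{t\sigma}-1)\,\hat{u}\quad\text{on }S.$$
They satisfy \eqref{eqn:length} with $2\sqrt{m}\,\Lambda$ in place of~$\Lambda$.
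If $y\in S\cap F$ and $\hat{u}(y)=0$, then $t\mapsto\psi_t(y)$ is a trajectory of~$X_{\sigma}$.
\end{Lemma}

\begin{proof}
Extend each coordinate of~$\hat{u}$ to a $\Lambda$-Lipschitz function on~$\Fb$ by McShane's formula.
By \eqref{eqn:boundary}, Lemma~\ref{lem:realize} applies to $x_t=b-(e^{t\sigma}-1)\hat{u}$.
\end{proof}

We say that a subset $\Inv$ of~$Q$ is \emph{invariant} if every trajectory of every field $X_{\sigma}$ starting in~$\Inv$ is defined for all time and stays in~$\Inv$.

\begin{Proposition}\label{prop:sharp}
\begin{enumerate}
  \item For any slice $F$ of~$Q$ and any $\alpha,\beta\in\partial F$,
  $$|u(\beta)-u(\alpha)|+|v(\beta)-v(\alpha)|\leq d(\alpha,\beta).$$
  \item Let $\Inv\subset Q$ be an invariant set on which $|u|/r$ is bounded.
  For any slice $F$ of~$Q$, any $y\in\Inv\cap F$, and any $\beta\in\partial F$,
  $$|u(\beta)|+|v(\beta)-b(y)|\leq d(y,\beta).$$
\end{enumerate}
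\end{Proposition}

\begin{proof}
We prove the two statements together.
For~(1), consider the sets $S=\partial F$, where $F$ ranges over the slices of~$Q$.
For~(2), consider the sets $S=\partial F\cup\{y\}$ with $y\in\Inv\cap F$.
Such a set is the boundary of the Riemann domain $F\smallsetminus\{y\}$, whose completion is~$\Fb$ because $m\geq 2$.
Define $\hat{u}=u$ on~$\partial F$ and $\hat{u}(y)=0$, and let $\hat{v}=\hat{u}+b$.
Set
$$\delta(\alpha,\beta)=|\hat{u}(\beta)-\hat{u}(\alpha)|+|\hat{v}(\beta)-\hat{v}(\alpha)|\qquad\text{for }\alpha,\beta\in S.$$
Let $k$ be the supremum of $\delta/d$ over all pairs in all the sets~$S$.
It is finite, by \eqref{eqn:lipschitz} and the assumption on~$\Inv$.
We may assume $k>0$, and we must show $k\leq 1$.

By Lemma~\ref{lem:straight}, there are pairs $(\alpha_i,\beta_i)$ in sets~$S_i$, at distance $d_i>0$, such that
$$\frac{\hat{u}(\beta_i)-\hat{u}(\alpha_i)}{d_i}\longrightarrow u_0\qquad\text{and}\qquad\frac{\hat{v}(\beta_i)-\hat{v}(\alpha_i)}{d_i}\longrightarrow v_0,$$
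with $|u_0|+|v_0|=k$ and $|v_0-u_0|=1$.
If $u_0=0$, then $k=1$.
Assume $u_0\neq 0$.

Apply Lemma~\ref{lem:extend} with $\Lambda=k$; the time $t_0$ does not depend on~$i$.
The set $\psi_t(S_i)$ is again one of our sets.
The map $\psi_t$ multiplies $\hat{u}$ by $e^{t\sigma}$ and preserves~$\hat{v}$.
Write the inequality $\delta\leq kd$ for the pair $(\psi_t\alpha_i,\psi_t\beta_i)$, bound the distance by \eqref{eqn:length}, and let $i\to\infty$.
We obtain
$$|e^{t\sigma}u_0|+|v_0|\leq k\,\big(|v_0-e^{t\sigma}u_0|^2+4mk^2t^2\big)^{1/2}\qquad\text{for }|t|\leq t_0.$$
Equality holds at $t=0$, so the derivatives of the two sides agree there:
$$\Big\langle\frac{u_0}{|u_0|}+k\,(v_0-u_0),\ \sigma u_0\Big\rangle=0.$$
This holds for all~$\sigma$.
By \eqref{eqn:transitive}, the unit vector $u_0/|u_0|$ equals $k\,(u_0-v_0)$, and $k=1$.
\end{proof}

Statement~(2) has the following consequence.
Let $\beta$ be a contact of a point $y\in\Inv$, and let $x\in\Inv\cap B(y)$.
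Then $d(x,\beta)=|(v(\beta)-b(x))-u(\beta)|$, so (2) applied to~$x$ is the equality case of the triangle inequality.
Therefore:
\begin{equation}\label{eqn:line}
\text{if }u(\beta)\neq 0,\text{ then }b\big(\Inv\cap B(y)\big)\subset b(\beta)+\RR\,u(\beta).
\end{equation}

\subsection{Propagation}\label{subsec:propagation}

\begin{Proposition}\label{prop:propagation}
Suppose that $Q$ contains a nonempty invariant set, each point of which has a contact where $u$ vanishes.
Then $u$ vanishes on the boundary of every slice of~$Q$.
\end{Proposition}

\begin{proof}
Let $\mathcal{A}$ be the union of all invariant sets on which $r$ is constant and $|u|\leq Kr$.
It is enough to prove that $\mathcal{A}=Q$.

We first claim that $\mathcal{A}$ contains every invariant set $\Inv$ as in the statement; in particular $\mathcal{A}\neq\emptyset$.
Let $y\in\Inv$ have a contact $\alpha$ with $u(\alpha)=0$.
Then $|u(y)|\leq Kr(y)$.
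For $x$ on the radius from $y$ to~$\alpha$, we have $d(x,\alpha)=r(x)$, hence
$$|u(\beta)|\leq K\,d(\alpha,\beta)\leq 2K\,d(x,\beta)\qquad\text{for all }\beta\in\partial F.$$
So Lemma~\ref{lem:extend} applies with $\hat{u}=0$ on the radius and $\Lambda=2K$.
The image of the radius under~$\psi_t$ has the same length, so $r(\psi_ty)\leq r(y)$ for $|t|\leq t_0$.
As $t_0$ is uniform, reversing time gives equality.
Thus the level sets of $r$ in~$\Inv$ are invariant, which proves the claim.

The set $\mathcal{A}$ is closed.
Indeed, a point $y$ of its closure satisfies $|u(y)|\leq Kr(y)$.
Lemma~\ref{lem:extend}, with $S=\partial F\cup\{y\}$ and $\hat{u}(y)=0$, shows that the trajectories of~$y$ are defined for a uniform time.
They are limits of trajectories in~$\mathcal{A}$, so they stay in its closure, and $r$ is constant along them.
Hence the level sets of $r$ in the closure of~$\mathcal{A}$ are invariant.

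The set $\mathcal{A}$ is open.
Let $\Inv_0$ be an invariant set on which $r=r_0$ and $|u|\leq Kr_0$.
Let $\Inv$ be the union, over $y\in\Inv_0$, of the open balls of center $y$ and radius $r_0/2$ in the slice of~$y$.
The set $\Inv$ is invariant, since the Euclidean ball $b(B(y))$ does not change as $y$ follows a trajectory.
It is open in each slice, and the fields $X_{\sigma}$ span a complement to the slices, so $\Inv$ is open in~$Q$.
Moreover $|u|\leq 3Kr$ on~$\Inv$.
Since $m\geq 2$, an open subset of~$E$ is not contained in a line.
So by \eqref{eqn:line}, the function $u$ vanishes at all contacts of all points of~$\Inv$.
By the claim, $\Inv\subset\mathcal{A}$.

As $Q$ is connected, $\mathcal{A}=Q$.
\end{proof}

\subsection{Points with two contacts}\label{subsec:two}

\begin{Proposition}\label{prop:two}
If some point of~$Q$ has two distinct contacts, then the conclusion of Theorem~\ref{thm:labels} holds for~$Q$.
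\end{Proposition}

\begin{proof}
Let $\alpha\neq\beta$ be contacts of $y\in F$, and set $\Delta u=u(\beta)-u(\alpha)$ and $\Delta v=v(\beta)-v(\alpha)$.
For $x$ on the chord of $\overline{B}(y)$ from $\alpha$ to~$\beta$, the distance from $x$ to $\{\alpha,\beta\}$ is at most a constant times $r(x)$.
Hence the map $\hat{u}$ which equals $u$ on~$\partial F$ and is affine on the chord is Lipschitz.
By Lemma~\ref{lem:extend}, for small~$t$ the points $\varphi_t\alpha$ and $\varphi_t\beta$ are joined by a straight segment.
Proposition~\ref{prop:sharp}.(1) then gives
$$|e^{t\sigma}\Delta u|+|\Delta v|\leq|\Delta v-e^{t\sigma}\Delta u|.$$
If $\Delta u$ and $\Delta v$ were both nonzero, then $e^{t\sigma}\Delta u$ would be parallel to $\Delta v$ for all $\sigma$ and all small~$t$, contradicting \eqref{eqn:transitive}.
By symmetry (Remark~\ref{rem:symmetry}) we may assume $\Delta u=0$, and then normalize so that $u(\alpha)=u(\beta)=0$.

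Let $\Inv$ be the union of all open straight segments, in all slices of~$Q$, whose two endpoints are boundary points where $u$ vanishes.
We have just seen that $\Inv\neq\emptyset$.
Consider such a segment $I\subset F$, with endpoints $\alpha,\beta$ and length $\ell=|v(\beta)-v(\alpha)|$.
For $x\in I$ and $\omega\in\partial F$, Proposition~\ref{prop:sharp}.(1) gives
$$2\,|u(\omega)|+\ell\leq d(\alpha,\omega)+d(\omega,\beta)\leq\ell+2\,d(x,\omega).$$
So $|u(\omega)|\leq d(x,\omega)$.
Lemma~\ref{lem:extend} thus applies with $\hat{u}=0$ on~$I$ and $\Lambda=1$.
For a uniform time, $\psi_t(I)$ is a segment of the same kind, so $\Inv$ is invariant.
Taking for $\omega$ a contact of~$x$, we also get $|u|\leq(K+1)\,r$ on~$\Inv$.

Suppose that a contact $\omega$ of $x\in I$ has $u(\omega)\neq 0$.
By \eqref{eqn:line}, the point $b(\omega)$ is on the line spanned by $b(I)$.
The radius from $x$ to~$\omega$ then runs along~$I$, so $\omega$ is an endpoint of~$I$, and $u(\omega)=0$ after all.
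Hence Proposition~\ref{prop:propagation} applies to~$\Inv$.
\end{proof}

\subsection{Leaves where contacts are unique}\label{subsec:one}

We now assume that every point $y\in Q$ has a single contact $\pi(y)$.
By Lemma~\ref{lem:halfspace}, each slice then looks locally like the complement of a convex set.
We create a point with two contacts in another leaf, by bending the boundary toward the inside of the slice.

\begin{Lemma}\label{lem:bend}
Let $F$ be a slice of~$Q$.
There are a point $y\in F$ and a neighborhood of $\pi(y)$ in~$\partial F$ on which $u$ or $v$ is constant.
\end{Lemma}

\begin{proof}
We may assume that $\partial F$ is not a single point.
By Lemma~\ref{lem:halfspace}.(3), the map $b\circ\pi$ does not have zero derivative everywhere.
So there are points $y_k\to y$ in~$F$ such that $\alpha=\pi(y)$ and $\beta_k=\pi(y_k)$ satisfy
$$\delta_k:=|b(\beta_k)-b(\alpha)|>0\qquad\text{and}\qquad d(y_k,y)=O(\delta_k).$$
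Note that $\delta_k\to 0$.
Normalize the frame so that $s=1$ on~$F$ and $u(\alpha)=v(\alpha)=0$.
We identify $\overline{B}(y)$ with its image under~$b$, so that $\alpha=0$.
Set $e=e(y)$ and $e_k=e(y_k)$; then $e_k=e+O(\delta_k)$.
Since $|b(y_k)|=d(y_k,\alpha)\geq r(y_k)$ and $b(y_k)=b(\beta_k)+r(y_k)\,e_k$, there is a constant $C_1$ with
\begin{equation}\label{eqn:height}
\langle b(\beta_k),e\rangle\geq-C_1\delta_k^2.
\end{equation}
Let $\gamma_k$ be the path which starts at~$\beta_k$, follows the radius toward~$y_k$ for a length~$\delta_k$, and then goes straight to $\delta_ke$.
For large~$k$, its second segment lies in $B(y)$ and satisfies $\langle b,e\rangle\geq\delta_k/2$.
The whole path is within distance $O(\delta_k)$ of~$\alpha$.
In particular $u(\beta_k)=O(\delta_k)$.

\smallskip
\noindent
$\bullet$ \textbf{Bending.}
Since $b=v-u$, by symmetry we may pass to a subsequence such that $|u(\beta_k)|\geq\delta_k/2$ and $u(\beta_k)/|u(\beta_k)|$ tends to a unit vector~$e'$.
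Consider the conformal vector field
$$Y(x)=2\langle z,x\rangle\,x-|x|^2z,\qquad\text{where }z=(4C_1+8)\,\big(e-2\langle e,e'\rangle\,e'\big).$$
It satisfies $\langle Y(e'),e\rangle=-(4C_1+8)$.
Apply Lemma~\ref{lem:localmotion}.(2) to~$Y$.
The map $\varphi_1$ sends a neighborhood of $\alpha$ in~$\Fb$ into the completion of a slice~$F_1$, and preserves labels.
Set $f=b\circ\varphi_1$.
On the boundary we have $f=v-e^Y(u)=b-Y(u)+O(|u|^3)$.
So \eqref{eqn:height} gives
\begin{equation}\label{eqn:above}
\langle f(\beta_k),e\rangle>0\qquad\text{for large }k.
\end{equation}
For $x$ near~$\alpha$ and $t\in[0,1]$, we have $u(\varphi_tx)=O(d(x,\alpha))$, by \eqref{eqn:lipschitz} and because $u(\varphi_t\alpha)=0$.
Since $\dd_uY=O(|u|)$, integrating \eqref{eqn:dw} gives a constant $C_2$ such that, near~$\alpha$,
\begin{equation}\label{eqn:distortion}
|\dd_x(f-b)|\leq C_2\,d(x,\alpha)\qquad\text{and}\qquad|f(x)-b(x)|\leq C_2\,d(x,\alpha)^2.
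\end{equation}

\smallskip
\noindent
$\bullet$ \textbf{A tangent ball survives.}
Let $B_{\eps}=\{x\in E\,|\,|x|^2<2\eps\langle x,e\rangle\}$, for $\eps$ small with $C_2\eps\leq 1/20$.
By \eqref{eqn:distortion}, the map $f$ is an embedding on the closure of $B_{\eps}\subset B(y)$.
For $x\in\partial B_{\eps}$ we have
$$|f(x)|^2\geq 0.81\,|x|^2\qquad\text{and}\qquad\eps\langle f(x),e\rangle\leq 0.55\,|x|^2,$$
so $f(\partial B_{\eps})$ misses $B_{\eps/2}$.
On the other hand, $f(\tau e)\in B_{\eps/2}$ for all small $\tau>0$.
Hence $f(B_{\eps})$ contains $B_{\eps/2}$.
The ball $B_{\eps/2}$ thus lifts to~$F_1$ through the points $\varphi_1(\tau e)$, and its center has $\varphi_1(\alpha)$ as a contact.

\smallskip
\noindent
$\bullet$ \textbf{The bent slice has a point with two contacts.}
Suppose not.
By Lemma~\ref{lem:halfspace}.(1), the half-space $H=\{x\in E\,|\,\langle x,e\rangle>0\}$ lifts to~$F_1$ through the points $\varphi_1(\delta_ke)$.
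For large~$k$, the compact path $f\circ\gamma_k$ lies in~$H$.
Indeed, by \eqref{eqn:above} and \eqref{eqn:distortion}, the function $\langle f,e\rangle$ starts positive, increases along the first segment of~$\gamma_k$, and is at least $\delta_k/2-O(\delta_k^2)$ on the second.
By uniqueness of lifts, $\varphi_1(\beta_k)$ belongs to the lift of~$H$.
This is absurd, since $\varphi_1(\beta_k)\in\partial F_1$.

\smallskip
By Proposition~\ref{prop:two}, the labels of~$F_1$ all share one coordinate.
So do the labels of the points of $\partial F$ near~$\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:labels}]
By Proposition~\ref{prop:two}, we may assume that contacts are unique in~$Q$.
Let $\Inv$ be the set of points $y\in Q$ such that $u$ vanishes on a neighborhood of $\pi(y)$ in the boundary of the slice.
By Lemma~\ref{lem:bend}, after using symmetry and normalizing the frame, $\Inv$ is nonempty.
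By Proposition~\ref{prop:propagation}, it remains to check that $\Inv$ is invariant.

Let $y\in\Inv\cap F$ and $\alpha=\pi(y)$.
Choose $\eps>0$ such that $u$ vanishes at all boundary points within distance $2\eps$ of~$\alpha$.
Let $\chi$ be the function equal to $0$ on $[0,\eps]$, equal to $1$ on $[2\eps,\infty)$, and affine in between.
The map $\hat{u}=\chi(d(\cdot,\alpha))\,u$ equals $u$ on~$\partial F$, and it is $3K$-Lipschitz whatever the value of~$\eps$.
So Lemma~\ref{lem:extend} gives maps $\psi_t$ for a uniform time, and they preserve $b$ near~$\alpha$.
They send a small ball of $B(y)$ tangent at~$\alpha$ to a ball tangent at $\varphi_t(\alpha)$, with the same image in~$E$.
By Lemma~\ref{lem:halfspace}.(1), this ball extends to a half-space, in which the point $y_t$ above $b(y)$ has contact $\varphi_t(\alpha)$.
The point $y_t$ depends continuously on~$t$, so it follows a trajectory of~$X_{\sigma}$.
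It belongs to~$\Inv$ by \eqref{eqn:boundary}.
\end{proof}

\section{Applications of Theorem~\ref{thm:labels}: completeness and fibrations}\label{sec:complete}

If no slice has a boundary, then the left-invariant vector fields tangent to the conjugates of~$N$ are complete on~$\Mt$.
They span~$\g$, so $M$ is complete by Lemma~\ref{lem:covering}.
Otherwise, Propositions \ref{prop:reducible} and~\ref{prop:volume} below apply in turn and show that $M$ is complete.
Together they thus prove Theorem~\ref{thm:group}.

\subsection{A fixed point at infinity}

We denote by $P_{\xi}$ the stabilizer of $\xi\in\Sph$ in~$G$.

\begin{Lemma}\label{lem:lifting}
Let $Q=Q(y,\xi)$.
\begin{enumerate}
  \item If $\Lab(y,\xi)=\emptyset$, then $D$ restricts to a covering $Q\to D(y)P_{\xi}$.
  \item Suppose that $\Lab(y,\xi)$ is nonempty and that all its elements have first coordinate~$\xi^*$.
  In an adapted frame with $a\xi^*=0$, the fields $X_{\sigma}$ are complete on~$Q$.
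  Every path in $D(y)(P_{\xi}\cap P_{\xi^*})$ starting at $D(y)$ lifts from~$y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In case~(1) each slice is a copy of~$E$, so the translations of~$b$ define complete flows.
Correcting the motions of Lemma~\ref{lem:leafmotion} by translations, we see that the $X_{\sigma}$ are complete too.
Lemma~\ref{lem:covering} applies to $(s,b):Q\to C\times E$.

In case~(2), the $X_{\sigma}$ are complete by Lemma~\ref{lem:extend} with $S=\Fb$ and $\hat{u}=0$.
The coset $D(y)(P_{\xi}\cap P_{\xi^*})$ is a level set of~$b$.
Lemma~\ref{lem:covering} applies to the map~$s$ on each component of its preimage in~$Q$.
\end{proof}

\begin{Proposition}\label{prop:reducible}
Suppose that some slice has nonempty boundary.
Then, up to symmetry, there is a point $\xi^*\in\Sph$ which is fixed by $j(\Gamma)$ and satisfies $\Lab(y,\xi^*)=\emptyset$ for all $y\in\Mt$.
\end{Proposition}

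\begin{proof}
If some leaf has two distinct labels, let $\mathcal{S}$ consist of two such labels.
Otherwise, let $\mathcal{S}$ consist of one label.
By Theorem~\ref{thm:labels} and symmetry, we may write $\mathcal{S}=\{(\xi^*,\eta_i)\}_i$.
The set
$$\mathcal{W}=\{(y,\xi)\in\Mt\times\Sph\ |\ \mathcal{S}\subset\Lab(y,\xi)\}$$
is nonempty, and open by Corollary~\ref{cor:persistence}.
For $(y,\xi)\in\mathcal{W}$, all elements of $\Lab(y,\xi)$ have first coordinate~$\xi^*$, by Theorem~\ref{thm:labels} and the choice of~$\mathcal{S}$.
Let $\mathcal{Z}$ be the set of $y\in\Mt$ with $\Lab(y,\xi^*)=\emptyset$.
It is closed, again by Corollary~\ref{cor:persistence}.
By Lemma~\ref{lem:lifting}.(1), right multiplication lifts to a continuous action on~$\mathcal{Z}$ of the universal cover $\widetilde{P}$ of $P_{\xi^*}$.

\smallskip
\noindent
$\bullet$ \textbf{If $(y,\xi)\in\mathcal{W}$, then $y\in\mathcal{Z}$.}
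Take a frame adapted to $Q^*=Q(y,\xi^*)$, with $s(y)=1$, and let $b_0=b(y)$.
By Lemma~\ref{lem:lifting}.(2), paths in the coset $\{g\,|\,g\xi^*=D(y)\xi^*,\ g\xi'=D(y)\xi'\}$ lift from~$y$, for all $\xi'$ near~$\xi$.
In the coordinates $(s,b)$ of~$Q^*$, these cosets are
$$\{(s,b)\ |\ sx+b=x+b_0\},$$
where $x$ ranges over a nonempty open subset of~$E$.
This property of~$Q^*$ is preserved by symmetry.
So if $Q^*$ has labels, we may assume by Theorem~\ref{thm:labels} and Lemma~\ref{lem:lifting}.(2) that the fields $X_{\sigma}$ are complete on~$Q^*$.

Let $\alpha$ be a contact of~$y$ in its slice of~$Q^*$, and let $(b_{\tau})_{\tau\in[0,1]}$ be the segment from $b_0$ to $b(\alpha)$.
Choose $x\neq 0$ in the open set, such that $x+b_0$ is not on this segment.
There is a path $(s_{\tau})$ in~$C$ with $s_0=1$ and $s_{\tau}x=x+b_0-b_{\tau}$.
The path $(s_{\tau},b_{\tau})$ lifts from~$y$.
From the point of parameter~$\tau$, we can bring $s$ back to~$1$ along the reversed path while keeping $b$ constant, since the $X_{\sigma}$ are complete.
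The resulting points form a lift of the closed segment $(b_{\tau})$ to the slice of~$y$.
This contradicts the fact that $\alpha$ is a boundary point.

\smallskip
\noindent
$\bullet$ \textbf{The set $\mathcal{W}$ is as large as possible.}
It is contained in
$$\mathcal{G}=\{(y,\xi)\in\Mt\times\Sph\ |\ \xi\neq\xi^*\text{ and }D(y)\xi\neq\eta_i\text{ for all }i\}.$$
The set $\mathcal{G}$ is connected, being the complement of finitely many closed submanifolds of codimension $m\geq 2$.
We show that $\mathcal{W}$ is closed in~$\mathcal{G}$, hence equal to it.

Let $(y',\xi')\in\mathcal{G}$ lie in the closure of~$\mathcal{W}$.
By Corollary~\ref{cor:persistence}, all elements of $\Lab(y',\xi')$ have first coordinate~$\xi^*$.
Choose $(y,\xi)\in\mathcal{W}$ close to $(y',\xi')$.
Let $F\ni y$ and $F'\ni y'$ be the slices of the two leaves, with frames $(a,c)$ and $(a',c')$ such that $a\xi^*=a'\xi^*=0$.
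Set $z=D(\cdot)\xi^*:\Mt\to\Sph$.
The coordinate $b$ equals $cz$ on~$F$ and $c'z$ on~$F'$.
In particular $F'$ is transverse to the fibers of~$z$, so the $\widetilde{P}$-orbit of~$y$ meets~$F'$.

Fix $i$, and let $\gamma:[0,1)\to F$ be a path of finite length from $y$ to a boundary point with label $(\xi^*,\eta_i)$.
Then $z\circ\gamma$ tends to~$\eta_i$.
Both $z(y)$ and $\eta_i$ differ from $D(y')\xi'=c'^{-1}(\infty)$, and since $m\geq 2$ we may assume that $z\circ\gamma$ avoids this point.
The path $\zeta=c'z\circ\gamma$ then has finite length in~$E$.
Write
$$c'^{-1}T_{\zeta(\tau)}a'=D(\gamma(\tau))\,k(\tau),\qquad k(\tau)\in P_{\xi^*}.$$
The path $k$ extends continuously to $\tau=1$.
Lift it to a path $\tilde{k}$ in~$\widetilde{P}$ with $y\cdot\tilde{k}(0)\in F'$.
Since $F\subset\mathcal{Z}$ by the first step, $\gamma'=\gamma\cdot\tilde{k}$ is a well-defined path of finite length in~$F'$.
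It does not converge in~$F'$, for otherwise $\gamma=\gamma'\cdot\tilde{k}^{-1}$ would converge in~$\Mt$.
So it tends to a point $\alpha'\in\partial F'$ with $b(\alpha')=c'\eta_i$.
We know that $u(\alpha')=0$, hence the label of~$\alpha'$ is $(\xi^*,\eta_i)$.
Thus $(y',\xi')\in\mathcal{W}$.

\smallskip
As $\mathcal{G}$ projects onto~$\Mt$, we get $\mathcal{Z}=\Mt$.
For $\gamma\in\Gamma$, the dense open sets $\mathcal{G}$ and $\gamma\cdot\mathcal{G}$ intersect.
The corresponding leaves have a label with first coordinate $j(\gamma)\xi^*$, and so $j(\gamma)\xi^*=\xi^*$.
\end{proof}

\subsection{Expanding the volume}

\begin{Proposition}\label{prop:volume}
Suppose that $j(\Gamma)$ fixes $\xi^*\in\Sph$ and that $\Lab(y,\xi^*)=\emptyset$ for all $y\in\Mt$.
Then $M$ is complete.
\end{Proposition}

\begin{proof}
The universal cover $\widetilde{P}$ of $P=P_{\xi^*}$ now acts on all of~$\Mt$.
Its orbits are the components of the fibers of the submersion $z=D(\cdot)\xi^*$.
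So $z$ induces a local homeomorphism from $\Sigma=\Mt/\widetilde{P}$ to~$\Sph$, still denoted by~$z$.
The group $\Gamma$ acts on~$\Sigma$, and $z$ is $\rho$-equivariant.

The space $\Sigma$ is Hausdorff.
Indeed, suppose $y_i\to y$ and $y_i\cdot k_i\to y'$.
The images of the $k_i$ in~$P$ converge, so after moving $y'$ in its orbit we may assume that the $k_i$ lie in the kernel of $\widetilde{P}\to P$.
Then $D(y')=D(y)$.
Let $B,B'$ be neighborhoods of $y,y'$ which $D$ maps homeomorphically onto the same ball.
For large~$i$, the set $B\cdot k_i$ is a lift of this ball which meets~$B'$.
So it equals $B'$, and $y'=y\cdot k_i$.

If $z:\Sigma\to\Sph$ is a homeomorphism, then every path in~$G$ lifts to~$\Mt$ from any starting point: use local sections of $z:\Mt\to\Sph$ and the action of~$\widetilde{P}$.
In that case $D$ is a covering.
We now assume that $z:\Sigma\to\Sph$ is not a homeomorphism, so that it has no global section, and derive a contradiction.

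For $x\in\Sigma$, view $E_x=\Sph\smallsetminus\{z(x)\}$ as a Euclidean space, defined up to scale.
Let $\mathcal{B}(x)$ be the set of closed balls $B\subset E_x$, possibly of radius zero, such that $z$ has a section over $\Sph\smallsetminus B$ passing through~$x$.
It contains all large balls.
For $B,B'\in\mathcal{B}(x)$, the set $\Sph\smallsetminus(B\cup B')$ is connected, so the two sections glue.
Hence $B\cap B'\neq\emptyset$, and every ball containing $B\cap B'$ belongs to $\mathcal{B}(x)$.
If $B,B'$ have centers $o,o'$ and radii at most~$R$, then $B\cap B'$ lies in a ball of radius $(R^2-|o-o'|^2/4)^{1/2}$.
So every sequence in $\mathcal{B}(x)$ whose radii tend to the infimum has convergent centers, and the limit $o(x)\in E_x$ does not depend on the sequence (compare \cite{kp94}).
The map $o:\Sigma\to\Sph$ is $\rho$-equivariant.
It is Borel, because it can be computed from a countable dense family of balls, and the condition $B\in\mathcal{B}(x)$ is open in~$x$.

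Let $g_t(x)\in G$ be the dilation of~$E_x$ with center $o(x)$ and ratio~$e^t$.
For $y\in\Mt$ above~$x$, the path $(g_t(x)D(y))_{t\in[0,1]}$ stays in $D(y)P$.
Let $\Phi(y)$ be the endpoint of its lift from~$y$.
The map $\Phi$ is a Borel bijection of~$\Mt$ which commutes with~$\Gamma$ and preserves each $\widetilde{P}$-orbit.

The bi-invariant Haar measure of~$G$ induces a finite measure on~$M$.
On~$\Mt$ it disintegrates over~$\Sigma$ into right-invariant measures on the orbits.
In the coordinates $(s,b)$ of an orbit, such a measure is a multiple of $\dd s\,\dd b$, where $\dd s$ is the Haar measure of~$C$.
If the adapted frame satisfies $c\,o(x)=0$, then $\Phi$ multiplies both $s$ and $b$ by the scalar $\exp(1)$.
So $\Phi$ multiplies the measure on each orbit by $\exp(m)$.
By Fubini's theorem it multiplies the volume of~$M$ by $\exp(m)$, which is absurd.
\end{proof}

\subsection{Fibrations}

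\begin{proof}[Proof of Corollary~\ref{cor:fibration}]
By Theorem~\ref{thm:group}, $\Mt$ is the double cover $\Spin(n,1)_0$ of~$G$.
The group $\Gamma$ is finitely generated and linear, so by Selberg's lemma we may assume it is torsion-free.
It then embeds in $G\times G$ and acts freely, properly, and cocompactly on~$G$.
By \cite[Th.\,1.3]{kas08} and \cite[Th.\,1.8]{gk17}, up to symmetry, $j$ is injective with image a cocompact lattice, and there is a $(j,\rho)$-equivariant map $f:\HH^n\to\HH^n$ with Lipschitz constant $<1$.
As in \cite{dgk16,gk17}, sending $g\in G$ to the unique fixed point of $g^{-1}\circ f$ defines a $j$-equivariant fibration $G\to\HH^n$.
Its fibers $\{g\,|\,gx=f(x)\}$ are copies of $\SO(n)$.
Their preimages in~$\Mt$ are copies of $\Spin(n)$, and the fibration descends to $M\to j(\Gamma)\backslash\HH^n$.
\end{proof}

\section{Completeness of flat manifolds}\label{sec:flat}

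In this section we prove Theorem~\ref{thm:flat}, following the same plan.
Let $(L,V)$ be either $(\SO(n,1)_0,\g)$ with $n\geq 3$, or $(\UU(n,1),\CC^{n,1})$ with $n\geq 2$.
Let $M$ be a closed affine manifold with developing map $D:\Mt\to V$ and linear holonomy $j:\Gamma\to L$.

\subsection{The two representations}

Let $\XX$ be the symmetric space of~$L$, that is, real or complex hyperbolic space.
Choose a base point $o\in\XX$ and a geodesic through~$o$, with endpoints denoted by $0$ and~$\infty$.
The translations $(a_h)_{h>0}$ along this geodesic can be parametrized so as to act by $h,1,h^{-1}$ on the summands of a decomposition
$$V=E\oplus V_0\oplus V_-.$$
Let $N$ be the unipotent radical of the stabilizer of~$\infty$; it fixes $E$ pointwise.
Every point of~$\XX$ is uniquely of the form $\nu a_ho$ with $\nu\in N$, and $(\nu,h)\in N\times\RR_{\geq 0}$ are coordinates on $(\XX\cup\partial_{\infty}\XX)\smallsetminus\{\infty\}$.

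Set $V(\infty)=E\oplus V_0$, and $V(l\infty)=l\,V(\infty)$ for $l\in L$.
The stabilizer of $\xi\in\partial_{\infty}\XX$ acts on $V/V(\xi)$ by Euclidean similarities.
For $\nu\in N$, the subspace $V(\nu 0)=\nu(V_0\oplus V_-)$ is complementary to~$E$, and
$$V(\infty)\cap V(\nu 0)=\nu V_0=\{z-U(\nu)z\ |\ z\in V_0\}$$
for a homomorphism $U:N\to\Hom(V_0,E)$.
We need two properties:
\begin{itemize}
  \item[(a)] the image of~$U$ is a nonzero vector space, all of whose nonzero elements are surjective;
  \item[(b)] for $\xi_1\neq\xi_2$, the set of $\xi$ with $V(\xi)\cap V(\xi_1)=V(\xi)\cap V(\xi_2)$ has empty interior.
\end{itemize}
For $V=\g$ we have $V_0=\cc$ and $U(T_u)\sigma=\sigma u$.
Then (a) is \eqref{eqn:transitive}, and (b) holds because $U$ is injective.
For $V=\CC^{n,1}$, the point $\xi$ is an isotropic line and $V(\xi)=\xi^{\perp}$.
The image of~$U$ consists of all $\CC$-linear maps from $V_0\simeq\CC^{n-1}$ to $E\simeq\CC$, which gives~(a).
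The equality in~(b) forces $\xi\subset\xi_1+\xi_2$, and $n\geq 2$.

\subsection{Slices and labels}

Fix a Euclidean norm on~$V$ invariant under the stabilizer of~$o$, and set $\|w\|_{lo}=|l^{-1}w|$.
Choose a smooth $j$-equivariant map $p:\Mt\to\XX$.
The metric $\|\dot{y}\|=\|\dot{D}\|_{p(y)}$ on~$\Mt$ is complete, and $p$ is Lipschitz.

A \emph{frame} is now an element $f\in L\ltimes V$; it acts on~$\XX$ through its linear part.
A \emph{slice} is a component $F$ of $\{y\,|\,fD(y)\in E\}$, with $b=fD$.
The \emph{leaf} $Q(y,\xi)$ is the component of~$y$ in $D^{-1}(D(y)+V(\xi))$.
It is a union of slices, for frames which map $D(y)+V(\xi)$ to $V(\infty)$ and differ by translations in~$V_0$.

On a slice, write $f\,p=\nu a_ho$.
The induced metric is $|\dd b|/h$.
Up to constants, the line element of~$\XX$ dominates each of
$$\frac{|\dd h|}{h},\qquad\frac{|\dd U(\nu)|}{h},\qquad\frac{|\nu^{-1}\dd\nu|}{\max(h,h^2)}.$$
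So $h$ and $U=U(\nu)$ are $K$-Lipschitz on~$F$, for some $K$ independent of the frame, and $\nu$ is Lipschitz along paths where $h$ is bounded.
As before, $h$ vanishes on~$\partial F$.
Hence $p$ has a limit $f^{-1}\nu(\alpha)0\in\partial_{\infty}\XX$ at each $\alpha\in\partial F$, which we call the \emph{label} of~$\alpha$.

Let $Y$ be an element of the Lie algebra of $L\ltimes V$, viewed as an affine vector field on~$V$, and consider the frames $f_t=e^{tY}f$.
The linear part of~$f_t$ maps $\dot{D}$ to $\dot{b}-Y(b)$.
We define the flow $\varphi_t$ by choosing the unique velocity $\dot{b}\in E$ such that
\begin{equation}\label{eqn:flatfield}
\dot{b}-Y(b)\in\nu\,(V_0\oplus V_-).
\end{equation}

\begin{Lemma}\label{lem:flatmotion}
\begin{enumerate}
  \item If $Y$ is the constant field $-z$, with $z\in V_0$ and $|z|\leq 1$, then \eqref{eqn:flatfield} defines a $K$-Lipschitz motion of~$F$ inside its leaf.
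  It preserves labels, and $b\circ\varphi_t=b-t\,Uz$ on~$\partial F$.
  In particular all slices of a leaf have the same labels.
  \item A label of $Q(y,\xi)$ is a label of $Q(y',\xi')$ for all $(y',\xi')$ close enough to $(y,\xi)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In~(1) we have $\dot{b}=-Uz$, and the speed in~$\Mt$ is $\|\nu z\|_{\nu a_ho}=|z|$.
We conclude as in Lemma~\ref{lem:leafmotion}.

For~(2), join $y$ to the boundary point by a path of finite length in its slice.
On this path $(\nu,b,h)$ stays in a compact subset of $N\times E\times\RR_{\geq 0}$.
On a compact neighborhood of that subset, $\dot{b}$ is a smooth function of $(\nu,b)$ of size $O(|Y|)$.
The speed in~$\Mt$ is also $O(|Y|)$ there, because $a_h^{-1}$ is bounded on $V_0\oplus V_-$.
So for small~$Y$, trajectories starting on the path stay in this neighborhood for $t\in[0,1]$, and $p$ moves a bounded distance along them.
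As in Lemma~\ref{lem:localmotion}, the image of the path under~$\varphi_1$ tends to a boundary point with the same label.
We conclude as in Corollary~\ref{cor:persistence}, choosing $Y$ such that $e^Yf$ maps $D(y')+V(\xi')$ to $V(\infty)$.
\end{proof}

Here is the flat analogue of Theorem~\ref{thm:labels}.
This time the sharp Lipschitz constant is zero.

\begin{Proposition}\label{prop:flatlabels}
A leaf $Q(y,\xi)$ has at most one label.
If it has a label~$\xi^*$, then the constant vector fields in $V(\xi)\cap V(\xi^*)$ are complete on it.
If it has none, then all constant vector fields in $V(\xi)$ are complete on it.
\end{Proposition}

\begin{proof}
Let $k\leq K$ be the supremum of $|U(\beta)-U(\alpha)|/d(\alpha,\beta)$ over all pairs of boundary points in all slices of the leaf.
Suppose $k>0$.
By Lemma~\ref{lem:straight}, there is a sequence of pairs along which $(b(\beta)-b(\alpha))/d$ tends to a unit vector~$e$, and $(U(\beta)-U(\alpha))/d$ tends to an element $U_0$ of the image of~$U$ with norm~$k$.
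Apply Lemma~\ref{lem:realize} to the motion of Lemma~\ref{lem:flatmotion}.(1), with $x_t=b-t\,Uz$.
The boundary values of~$U$ do not change, so the definition of~$k$ and \eqref{eqn:length} give in the limit
$$1\leq|e-t\,U_0z|^2+K^2t^2\qquad\text{for }|t|\leq t_0.$$
Hence $e$ is orthogonal to the image of~$U_0$, contradicting~(a).

So $U$ takes a single value $U^*$ on the boundary.
In other words, any two labels $\xi_1,\xi_2$ satisfy $V(\xi)\cap V(\xi_1)=V(\xi)\cap V(\xi_2)$.
By Lemma~\ref{lem:flatmotion}.(2), this remains true when $\xi$ is perturbed, and (b) gives $\xi_1=\xi_2$.

Lemma~\ref{lem:realize} with $x_t=b-t\,U^*z$ shows that the flow of the constant field $z-U^*z$ is defined for a uniform time on the leaf, hence complete.
If there is no label, each slice is a copy of~$E$, and we argue as in Lemma~\ref{lem:lifting}.(1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}

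Suppose that $M$ is incomplete.
The subspaces $lE$, for $l\in L$, span~$V$.
So by Lemma~\ref{lem:covering}, some leaf has a label~$\xi^*$.
Set $V^*=V(\xi^*)$.
Let $\mathcal{W}$ be the set of $(y,\xi)$ such that $Q(y,\xi)$ has label~$\xi^*$; it is open and nonempty.
Let $\mathcal{Z}$ be the closed set of points $y$ such that $Q(y,\xi^*)$ has no label.
By Proposition~\ref{prop:flatlabels}, the group $V^*$ acts on~$\mathcal{Z}$ by translations.

\smallskip
\noindent
$\bullet$ \textbf{If $(y,\xi)\in\mathcal{W}$, then $y\in\mathcal{Z}$.}
Suppose that $Q(y,\xi^*)$ has a label~$\xi_1$.
After perturbing~$\xi$, property~(a) gives
$$V^*=\big(V^*\cap V(\xi)\big)+\big(V^*\cap V(\xi_1)\big).$$
Translations in the first summand are defined at~$y$, and those in the second are defined on all of $Q(y,\xi^*)$.
So every segment of $D(y)+V^*$ issued from $D(y)$ lifts from~$y$.
This is impossible for the segment leading to a contact of~$y$.

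\smallskip
\noindent
$\bullet$ \textbf{We have $\mathcal{W}=\Mt\times(\partial_{\infty}\XX\smallsetminus\{\xi^*\})$.}
By connectedness, it is enough to show that a point $(y',\xi')$ of the closure of~$\mathcal{W}$ with $\xi'\neq\xi^*$ lies in~$\mathcal{W}$.
Choose $(y,\xi)\in\mathcal{W}$ close to it, and let $F\ni y$ and $F'\ni y'$ be the two slices.
Their directions are complementary to~$V^*$, and $F\subset\mathcal{Z}$.
Projection along~$V^*$ therefore lifts to a map $F\to F'$.
It takes a path of finite length which diverges in~$\Mt$ to another such path.
So $F'$ has a boundary point, whose label is $\xi^*$ by Lemma~\ref{lem:flatmotion}.(2) and Proposition~\ref{prop:flatlabels}.

It follows that $\mathcal{Z}=\Mt$ and that $\xi^*$ is the only label, so $j(\Gamma)$ fixes~$\xi^*$.
Moreover $\Mt\simeq\Sigma\times V^*$, where $\Sigma$ is any slice of a leaf in~$\mathcal{W}$.
We view $\Sigma=\Mt/V^*$ as a Riemann domain $b:\Sigma\to V/V^*$.
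It has nonempty boundary.
The group $\Gamma$ acts on it by similarities, and some compact set meets every orbit.

\smallskip
\noindent
$\bullet$ \textbf{Contacts in~$\Sigma$ are unique.}
This is Fried's argument \cite{fri80}.
Suppose that $x\in\Sigma$ has two contacts $\alpha\neq\beta$, and let $e$ be the unit vector pointing from $\alpha$ to~$x$.
Let $x_k\to\alpha$ along the radius.
After extraction, there are $\gamma_k\in\Gamma$ such that $\gamma_k^{-1}x_k$ converges in~$\Sigma$ and the rotational parts of the $\gamma_k$ converge.
Choose $l(k)>k$ with $r(x_k)/r(x_{l(k)})\to\infty$, and set $g_k=\gamma_k\gamma_{l(k)}^{-1}$.
Then $d(g_kx_{l(k)},x_k)=o(r(x_k))$, the rotational part of $g_k$ tends to the identity, and its ratio tends to infinity.
So the ball $g_kB(x)$ contains~$x_k$, and its image under~$b$ converges to the half-space $\{\langle\,\cdot-b(\alpha),e\rangle>0\}$.
This open half-space contains $b(\beta)$.
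For large~$k$, the closed segment from $x_k$ to~$\beta$ therefore lies in $g_kB(x)\subset\Sigma$, which is absurd.

\smallskip
\noindent
$\bullet$ \textbf{The volume of~$M$ vanishes.}
By Lemma~\ref{lem:halfspace}, the map $b\circ\pi:\Sigma\to V/V^*$ is locally Lipschitz and constant along rays.
So its differential is not surjective wherever it exists.
For $y\in\Mt$ above $x\in\Sigma$, let $X(y)\in V$ be the lift of $b(x)-b(\pi(x))$ with least norm at $p(y)$.
This defines a Lipschitz vector field $X$ on~$M$.
The maps $D_t=D-tX:\Mt\to V$ are equivariant under the affine holonomy.
Let $\omega$ be a constant volume form on~$V$; it is $L$-invariant.
By Stokes' theorem, as in \cite{gh84}, the integral $\int_MD_t^*\omega$ does not depend on~$t$ (approximate $X$ by smooth fields in $W^{1,\dim V}$).
For $t=0$ it is the volume of~$M$.
For $t=1$ it is zero, because the projection of $D_1$ to $V/V^*$ factors through $b\circ\pi$.
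This contradiction proves Theorem~\ref{thm:flat}. \qed

\subsection{Holomorphic Riemannian metrics}

\begin{proof}[Proof of Corollary~\ref{cor:holo}]
Up to a constant factor, a holomorphic Riemannian metric of constant curvature in dimension three is locally isometric to one of two models \cite{dz09}.
The first is $\CC^3\simeq\mathfrak{sl}_2(\CC)$, with isometry group $\OO(3,\CC)\ltimes\CC^3$.
The second is $\SL_2(\CC)$, with isometry group $\OO(4,\CC)$.
So a cover of degree at most two is modeled on $\g$ or on~$G$, where $G=\PSL_2(\CC)\simeq\SO(3,1)_0$.
By Theorems \ref{thm:group} and~\ref{thm:flat}, the holomorphic developing map identifies the universal cover with $\CC^3$ or $\SL_2(\CC)$.
The second assertion follows from the theorem of Dumitrescu--Zeghib quoted in the introduction.
\end{proof}

\end{document}
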